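\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{The exact Fourier decay rate of Cantor measures with a typical ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

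\begin{abstract}
For $\la\in(0,1)$ let $\ga(\la)$ be the best exponent of power decay of the Fourier transform of the Bernoulli convolution with ratio $\la$. Erd\H os proved that $\ga(\la)>0$ almost everywhere. We show that
\[
\ga(\la)=\sup_{q>0}\frac1q\left(\frac{\log\int_0^1|\cos\pi y|^q\,dy}{\log\la}-1\right)
\]
for almost every $\la\le 0.646$, a range which contains all the Cantor measures in the family. The right-hand side is an upper bound for every transcendental $\la\in(0,1)$, and it is correct up to a factor of two for almost every $\la\in(0,1)$. For an explicit range of smaller exponents we also compute the local Hausdorff dimension of the Erd\H os--Kahane exceptional sets.
\end{abstract}

\maketitle

\section{Introduction}

Fourier transforms of Cantor measures arise in the uniqueness problem for trigonometric series and in the study of absolute continuity. For $\la\in(0,1)$ let $\mu_\la$ be the law of $\sum_{n\ge0}i_n\la^n$, where the digits $i_n\in\{0,1\}$ are independent and unbiased. For $\la<1/2$ this is, up to a dilation, the natural measure on the middle-$(1-2\la)$ Cantor set $C_\la$. We have
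\[
|\widehat\mu_\la(t)|=\prod_{n\ge0}|\cos\pi\la^nt|,\qquad\text{and we put}\qquad
\ga(\la):=\liminf_{t\to\infty}\frac{-\log|\widehat\mu_\la(t)|}{\log t}.
\]
Thus $2\ga(\la)$ is the Fourier dimension of $\mu_\la$, not truncated at $1$.

Erd\H os \cite{E39} and Salem \cite{Sa} showed that $\widehat\mu_\la$ tends to zero unless $1/\la$ is a Pisot number other than $2$. Erd\H os \cite{E40} proved that $\ga(\la)>0$ for almost every $\la$, and Kahane \cite{Ka} observed that the exceptional set has Hausdorff dimension zero. This theorem is a main input in Shmerkin's work \cite{Sh14} on absolute continuity. Peres, Schlag and Solomyak \cite{PSS} gave explicit upper bounds for the dimension of the sets
\[
\La(\ga):=\{\la\in(0,1):\ga(\la)\le\ga\},
\]
and Dai, Feng and Wang \cite{DFW} proved power decay for certain algebraic ratios. See \cite{Sah} for a survey. One has $\ga(\la)=0$ for reciprocals of Salem numbers and of Pisot numbers other than $2$, and $\ga(2^{-1/k})=k$. As far as we know, the typical value of the exponent in the theorem of Erd\H os has not been determined on any interval of parameters.

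Put $\chi=\chi(\la):=-\log\la$ and
\begin{equation}\label{eq:def}
M(q):=-\log\int_0^1|\cos\pi y|^q\,dy,\qquad \ga_*(\la):=\sup_{q>0}\frac{M(q)-\chi}{q\chi}.
\end{equation}
Let $\bar q=\bar q(\la)$ be the solution of $M(\bar q)=2\chi$, and let $\la_0:=e^{5/2}/(6\pi)=0.6463\ldots$. Our main theorem determines the typical exponent on $(0,\la_0]$.

\begin{theorem}\label{th:1}\
\begin{enumerate}[{\rm(i)}]
\item For every transcendental $\la\in(0,1)$ we have $\ga(\la)\le\ga_*(\la)$.
\item For almost every $\la\in(0,\la_0]$ we have $\ga(\la)=\ga_*(\la)$.
\item For almost every $\la\in(\la_0,1)$ we have $\ga(\la)>\ga_*(\la)/2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Numerically, $\ga_*(1/3)\approx0.030$ and $\ga_*(1/2)\approx0.113$. The formula has a simple meaning. There are about $\la^{-n}$ essentially different frequencies of size $\la^{-n}$, and at each of them $|\widehat\mu_\la|$ is essentially a product of $n$ cosines. If the arguments of these cosines were independent, the largest product would be about $\la^{n\ga_*}$, as for a branching random walk (cf.~\cite{Bi}).
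\end{remark}

We next measure the set of ratios for which the decay is slower. Let
\[
\Delta(\la,\ga):=\lim_{\de\to0^+}\dim_H\big(\La(\ga)\cap(\la-\de,\la+\de)\big).
\]

\begin{theorem}\label{th:2}
Let $\la\in(0,1)$ and $0<\ga<\ga_*(\la)$, and let $q$ be the solution of $M'(q)=\ga\chi$.
\begin{enumerate}[{\rm(i)}]
\item If $q\le\bar q$, then $\Delta(\la,\ga)=2+q\ga-M(q)/\chi$.
\item If $q>\bar q$, then $2+q\ga-M(q)/\chi\le\Delta(\la,\ga)\le\bar q\ga$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $\la\le\la_0$, part (i) applies on the non-degenerate interval $M'(\bar q)/\chi\le\ga<\ga_*(\la)$. Two cases are left open: we do not prove that $\ga=\ga_*$ almost everywhere on all of $(\la_0,1)$, and we do not find the exact value in Theorem \ref{th:2} (ii). In both cases the obstacle is the term $\be^{-dp}\max F$ in Proposition \ref{prop:key}.
\end{remark}

Our scheme comes from Huang and Kong \cite{HK}, who studied the set of $\la$ for which $C_\la$ meets a fixed translate of itself. They code each parameter by a sequence of digits and read the codes of nearby parameters in one frozen base. The local dimension of the parameter set is then the entropy of the frozen system divided by $-\log\la$. We do the same with a frequency in place of the translation. The code, as in \cite{E40,Ka}, is the sequence of integer parts of $\xi\la^{-n}$.

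In \cite{HK} the frozen system is a full shift. Here it is a linear recurrence driven by phases over which we have no control, and the main work is to compute its entropy uniformly in these phases. For this we sum a variance against an entropy gain over an unbounded range of scales. An idea of this kind underlies the proof of the exact overlaps conjecture by Kittle and Kogler \cite{KK}; see also \cite{OAI} and the earlier entropy methods of \cite{Ho,Sh19,Va}. At the level of cumulants, the near independence of lacunary sequences with transcendental ratio was shown by Aistleitner, Kabluchko and Prochno \cite{AKP}. None of these results is used in the proofs.

Section \ref{sec:pre} introduces the frozen system. In Section \ref{sec:entropy} we prove an entropy inequality for it, and in Section \ref{sec:upper} we deduce an upper bound for the dimension of $\La(\ga)$. In Section \ref{sec:th1} we construct frequencies at which $\widehat\mu_\la$ is large and prove Theorem \ref{th:1}. Theorem \ref{th:2} is proved in Section \ref{sec:th2}.

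\section{Preliminaries}\label{sec:pre}

This section collects the properties of $M$, of the frozen system and of Fisher information that we need. We write $\T=\R/\Z$, and $\|y\|$ for the distance from $y$ to $\Z$.

\subsection{The function $M$}
Let $\varphi(y):=\log|\cos\pi y|$, and let $\rho_q:=e^{q\varphi+M(q)}$, a probability density on $\T$. Differentiating $e^{M(q)}=\sqrt\pi\,\Gamma(\frac q2+1)/\Gamma(\frac{q+1}2)$ gives
\begin{equation}\label{eq:M'}
M'(q)=-\int\varphi\rho_q=\sum_{k\ge1}\frac{(-1)^{k-1}}{q+k}=\int_0^\infty\frac{e^{-(q+1)s}}{1+e^{-s}}\,ds .
\end{equation}
So $M$ is strictly concave and increases from $0$ to $\infty$, while $M'$ decreases from $\log2$ to $0$ and $qM'(q)<1/2$. The function
\[
H(q):=\int\rho_q\log\rho_q=M(q)-qM'(q)
\]
increases from $0$ to $\infty$. Define $q_\la$ by $H(q_\la)=\chi$. The supremum in \eqref{eq:def} is attained at $q_\la$, and $\ga_*(\la)=M'(q_\la)/\chi$.

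\begin{lemma}\label{lem:M}
If $\la\le\la_0$, then $q_\la<\bar q$.
\end{lemma}
\begin{proof}
We have $M(3)=\log(3\pi/4)$ and $M'(3)=5/6-\log2$. Hence $H(3)=-\log\la_0$, so $q_\la\ge3$. Also $2H(3)-M(3)=\log(48\pi)-5>0$. Since $(1+e^{-s})^{-1}$ is increasing, \eqref{eq:M'} gives $-M''\ge M'/(q+1)$. Therefore $(2H-M)'=-2qM''-M'\ge0$ for $q\ge1$, and $M(q_\la)<2H(q_\la)=2\chi$.
\end{proof}

\subsection{The frozen system}
From now on $\be>1$ is a fixed transcendental number. Define spaces of sequences $u=(u_j)_{j\in\Z}$ by
\[
V_0:=\{0\},\qquad V_1:=\{(b\be^j):b\in\R\},\qquad V_2:=\{((a+bj)\be^j):a,b\in\R\}.
\]
For $d=1,2$ the coefficient $b=b(u)$ is a linear functional on $V_d$ with kernel $V_{d-1}$. Any $d$ consecutive terms are coordinates on $V_d$, and the shift acts on $V_d$ with determinant $\be^d$. We fix a Lebesgue measure on $V_d$, which for $d=0$ is the unit mass.

The space $V_2$ describes the differences of nearby geometric progressions $x_j=\xi\zeta^j$. Indeed, $x_{n+j}=x_n^{j+1}/x_{n-1}^j$ has partial derivatives $(j+1)\zeta^j$ and $-j\zeta^{j+1}$. So let two progressions $x,x'$ differ by at most $1$ at $n-1$ and at $n$, and let $u\in V_2$ have these differences as $u_{-1},u_0$. Then for fixed $P$
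\begin{equation}\label{eq:freeze}
x'_{n+j}=x_{n+j}+u_j+o(1)\quad(1\le j\le P)\qquad\text{as }x_n\to\infty\text{ and }\zeta\to\be,
\end{equation}
and the error is small in the $C^1$ norm as a function of $u$.

Let $d\in\{1,2\}$. The Euclidean norms $|u|_i:=(\sum_{j\le i}u_j^2)^{1/2}$ on $V_d$ are carried to one another by the shift, and
\begin{equation}\label{eq:norms}
|u_j|\le|u|_j\le C(1+|i-j|)\be^{j-i}|u|_i\qquad(i,j\in\Z).
\end{equation}
Let $G_i$ be a standard Gaussian vector of $(V_d,|\cdot|_i)$. For $i<k$ we have $G_i=G_k+G_{i,k}$ in law, where $G_{i,k}$ is a centred Gaussian vector independent of $G_k$. Since $|u|_{i+2}>|u|_i$ for $u\ne0$, there is $c>0$ such that
\begin{equation}\label{eq:cov}
c\Cov G_i\le\Cov G_{i,k}\le\Cov G_i\qquad(k\ge i+2).
\end{equation}

\subsection{Entropy and Fisher information}
For a random variable $X\in\T^n$ with density $f$ put $D(X)=D(f):=\int f\log f\ge0$. Mutual information is denoted by $I$. We use the chain rule, the data processing inequality and the following standard facts (cf.~\cite{CT}):
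\begin{gather*}
D(X,X')=D(X)+D(X')+I(X;X'),\qquad \E g(X)\le D(X)+\log\textstyle\int e^g,\\
D(X)-D(X+X')=I(X';X+X')\quad\text{if $X$ and $X'$ are independent.}
\end{gather*}
Let $\Hel(f,f'):=\|\sqrt f-\sqrt{f'}\|_2$ be the Hellinger distance. Its square is jointly convex and is at most the relative entropy of $f$ with respect to $f'$.

Fix $\de>0$. Let $Z_j$ be independent $N(0,\de^2)$ variables, and let $z$ be the density of $(Z_1,\dots,Z_n)$ modulo $1$. A density on $\T^n$ is called \emph{noisy} if it is the convolution of $z$ with a probability measure. An element $u\in V_d$ acts on $\T^n$ by the translation $\tau_u$ through $(u_1,\dots,u_n)$, and $\partial_u$ is the derivative in this direction. Let $f_\ell:=\E\,\tau_{G_\ell}f$, and put
\[
J(f;u):=\int\frac{(\partial_uf)^2}{f}=4\|\partial_u\sqrt f\|_2^2,\qquad J_\ell(f):=\E J(f;G_\ell),\qquad w_\ell:=J_\ell(z_\ell).
\]
The quantity $J(f;u)$ is a quadratic form in $u$. It is convex in $f$, so it decreases under convolution.

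\begin{lemma}\label{lem:fisher}
There is $C=C(\be,\de)$ such that the following hold for all $n$, all noisy densities $f$ on $\T^n$, all $\ell\in\Z$ and all $u\in V_d$.
\begin{enumerate}[{\rm(i)}]
\item $J_\ell(f_\ell)\le w_\ell$, and $\sum_{\ell\in\Z}w_\ell\le Cn$.
\item $D(f_\ell)-D(f_{\ell-1})\le CJ_\ell(f_\ell)$, and $D(f_\ell)\le D(z_\ell)\to0$ as $\ell\to-\infty$.
\item $\Hel(f_\ell,\tau_uf_\ell)\le|u|_\ell\sqrt{w_\ell}$, and
$\|\partial_u\sqrt{f_\ell}\|_2\le\Hel(f_\ell,\tau_uf_\ell)+C|u|_\ell^2\sqrt{w_{\ell+2}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The comparisons of $f_\ell$ with $z_\ell$ follow from convexity. Let $G$ be a centred Gaussian vector and $f^G:=\E\tau_Gf$. Differentiating $D$ along the heat flow (de Bruijn's identity) gives
\[
\tfrac12\E J(f^G;G)\le D(f)-D(f^G)\le\tfrac12\E J(f;G).
\]
The upper bound gives the first claim in (ii). The lower bound and \eqref{eq:cov} give $cw_\ell/2\le D(z_{\ell+2})-D(z_\ell)$. These differences add up to at most $2D(z)=2nD(Z_1)$, which proves (i).

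The vector $G_\ell$ has an independent Gaussian summand in the direction $(\be^j)$ whose variance tends to infinity as $\ell\to-\infty$. Since $\be$ is transcendental, $\sum k_j\be^j\ne0$ for all non-zero $k\in\Z^n$. So all non-trivial Fourier coefficients of $z_\ell$ tend to zero. They are dominated by those of $z$, so $z_\ell\to1$ uniformly. This proves (ii).

The first claim in (iii) follows from $\Hel(f_\ell,\tau_uf_\ell)\le\|\partial_u\sqrt{f_\ell}\|_2$. By Taylor's formula in $L^2$, for the second it suffices to show that $\|\partial^2\sqrt{f_\ell}\|_2^2\le Cw_{\ell+2}$ when $\partial=\partial_u$ and $|u|_\ell=1$. By \eqref{eq:cov} we can write $f_\ell=\int\tau_{tu}g\;\kappa(t)\,dt$, where $\kappa$ is the $N(0,c)$ density and $g$ is a convolution of $f_{\ell+2}$ with a probability measure. Then $\partial^2f_\ell=\int\tau_{tu}\partial g\;\kappa'(t)\,dt$, and by the Cauchy--Schwarz inequality
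\[
A:=\int\frac{(\partial^2f_\ell)^2}{f_\ell}\le J(g;u)\int\frac{(\kappa')^2}{\kappa}\le Cw_{\ell+2}.
\]
Integration by parts gives $B:=\int(\partial f_\ell)^4/f_\ell^3=\frac32\int(\partial f_\ell)^2\partial^2f_\ell/f_\ell^2\le\frac32\sqrt{AB}$. Hence $\|\partial^2\sqrt{f_\ell}\|_2\le\frac12\sqrt A+\frac14\sqrt B\le\sqrt A$.
\end{proof}

\section{An entropy inequality}\label{sec:entropy}

Let $d\in\{1,2\}$ and let $W$ be a bounded random element of $V_d$. The aim of this section is to show that, if $W$ is spread out at most scales, then any bias of its terms modulo $1$ is paid for in full by a loss of entropy of $W$.

Let $U^i:=\sum_{k\ge i}G_{k,k+1}$ for $i\ge0$, where the summands are independent of each other and of $W$. Then $U^i$ has the law of $G_i$. Put $U:=U^0$ and $\F_i:=\sigma(G_{k,k+1}:0\le k<i)$. Let $W^i:=W+U^i$, and let $h_i$ be its differential entropy. By data processing, $0\le h_i-h_{i+1}\le d\log\be$. For $\varrho>0$ put
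\[
\pi_i(\varrho):=\sup_g\PP\big(|\be^ib(U^i)-g(W^i)|\le\varrho\big),
\]
where $g$ runs over measurable functions. Now let $W$ depend on an integer $T\to\infty$. We call the sequence \emph{diffuse} if
\[
\lim_{\varrho\to0}\limsup_{T\to\infty}\frac1T\sum_{0\le i<T}\pi_i(\varrho)=0.
\]
With noise $(Z_j)$ independent of everything else, put $X_j:=W_j+Z_j$ and $Y_j:=X_j+U_j$ modulo $1$. We write $X_{i,k}:=(X_j)_{i<j\le k}$, and similarly for $Y$.

\begin{proposition}\label{prop:entropy}
Every diffuse sequence has a subsequence along which the limits
\[
D_n:=\lim_T\frac1T\sum_{0\le i<T}D(X_{i,i+n}),\qquad\eta:=\lim_T\frac{h_0-h_T}T
\]
exist and satisfy $\limsup_{n\to\infty}D_n/n\le\eta$.
\end{proposition}

The proof uses three lemmas. Put
\[
S(i,k):=I(\F_\infty;Y_{i,k}\mid\F_i)=D(X_{i,k})-D\big((X+U^i)_{i,k}\big),\qquad B(i,k):=D(X_{i,k})+S(i,k).
\]
Fix $0\le e<i<k$, and let $\A_\ell:=\sigma(\F_\ell,Y_{e,i})$ for $\ell\ge e$.

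\begin{lemma}\label{lem:super}
We have $S(i,k)\le h_i-h_k+\de^{-2}$ and
\[
I(\F_i;X_{i,k}\mid\A_e)+I(\F_i;Y_{i,k}\mid\A_e)\le B(e,k)-B(e,i)-B(i,k)+\de^{-2}.
\]
\end{lemma}
\begin{proof}
Data processing and the capacity bound for a Gaussian channel give
\begin{equation}\label{eq:channel}
I(\F_\infty;Y_{e,i}\mid\F_i)\le\frac{\E|U^i|_i^2}{2\de^2}\le\de^{-2}.
\end{equation}
Using this for $(i,k)$ in place of $(e,i)$, we get
\[
S(i,k)\le I(\F_k;W+U\mid\F_i)+\de^{-2}=h_i-h_k+\de^{-2}.
\]
Next, the chain rule gives
\[
S(e,k)=S(e,i)+I(\F_i;Y_{i,k}\mid\A_e)+I(\F_\infty;Y_{e,k}\mid\F_i)-I(\F_\infty;Y_{e,i}\mid\F_i).
\]
By \eqref{eq:channel} the last two terms together are at least $S(i,k)-\de^{-2}$. Finally, $\F_\infty$ is independent of $X$, so
\[
I(\F_i;X_{i,k}\mid\A_e)\le I(\F_\infty,X_{e,i};X_{i,k})=D(X_{e,k})-D(X_{e,i})-D(X_{i,k}).\qedhere
\]
\end{proof}

The next lemma shows that $Y_{e,i}$ leaves $U$ uncertain in every direction.

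\begin{lemma}\label{lem:cov}
Given $\ep,\varrho>0$ there are $L_1\ge1$ and $\kappa>0$, depending only on $\ep,\varrho,\be$, such that for $\ell\ge e$ the inequality $\Cov(U\mid\A_\ell)\ge\kappa\Cov G_\ell$ fails with probability at most
\[
\ep_\ell:=\ep+2\pi_\ell(\varrho)+4\pi_{\ell+L_1}(\varrho).
\]
\end{lemma}
\begin{proof}
We have $\A_\ell\subset\sigma(W^\ell,\F_\ell,Z)$, and $(\F_\ell,Z)$ is independent of $(W^\ell,U^\ell)$. So $\be^\ell b(U)$ is within $\varrho$ of its conditional mean given $\A_\ell$ with probability at most $\pi_\ell(\varrho)$. By Chebyshev's inequality,
\begin{equation}\label{eq:var}
\PP\big(\Var(\be^\ell b(U)\mid\A_\ell)\le\varrho^2/2\big)\le2\pi_\ell(\varrho).
\end{equation}
This settles the case $d=1$.

Let $d=2$, $A:=\sqrt{2/\ep}$ and $L_1\ge1+8A/\varrho$. Consider the functionals $a'(u)=u_\ell$ and $b'(u)=\be^\ell b(u)$, and note that $u_{\ell+L_1}=\be^{L_1}(a'+L_1b')(u)$. Define two random seminorms on functionals by
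\[
\|g\|_1^2:=\Var(g(U)\mid\A_\ell),\qquad\|g\|_2^2:=\be^{2L_1}\E\big[\Var(g(U)\mid\A_{\ell+L_1})\mid\A_\ell\big].
\]
Then $\|g\|_2\le\be^{L_1}\|g\|_1$. Both $\|a'\|_1^2$ and $\|a'+L_1b'\|_2^2$ have expectation at most $1$. By Markov's inequality and \eqref{eq:var}, outside an event of probability at most $\ep_\ell$ we have
\[
\|a'\|_1\le A,\qquad\|a'+L_1b'\|_2\le A,\qquad\|b'\|_1\ge\varrho/2,\qquad\|b'\|_2\ge\varrho/2.
\]
In that case every $g=xa'+yb'$ satisfies
\[
(1+\be^{L_1})\|g\|_1\ge\|g\|_1+\|g\|_2\ge\frac\varrho2\big(|y|+|y-L_1x|\big)-2A|x|\ge\frac\varrho4\big(|x|+|y|\big).\qedhere
\]
\end{proof}

If neither $X_{i,k}$ nor its translate $Y_{i,k}$ carries information about $U$ at some scale, then the law of $X_{i,k}$ is almost invariant at that scale. The following lemma makes this precise.

\begin{lemma}\label{lem:scale}
Given $\ep,\varrho>0$ there are positive integers $R,L$ and a constant $C_*$, depending only on $\ep,\varrho,\be,\de$, with the following property. Let $f$ be the density of $X_{i,k}$ on $\T^{k-i}$. For $\ell\ge e$ and $s:=\ell-i-R$,
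\[
J_s(f_s)\le C_*I_\ell+2\ep_\ell(w_s+w_{s+2}),
\]
where $I_\ell:=I(\F_{\ell+L};X_{i,k}\mid\A_\ell)+I(\F_{\ell+L};Y_{i,k}\mid\A_\ell)$.
\end{lemma}
\begin{proof}
Shift the indices so that $i=0$, and smooth $X_{i,k}$ and $Y_{i,k}$ by an independent copy of $G_s$. Let $g,g'$ be the conditional densities of the smoothed $X_{i,k}$ given $\A_\ell$ and given $\A_{\ell+L}$. Let $r,r'$ be those of the smoothed $Y_{i,k}$. By data processing,
\[
\E\Hel(g,g')^2+\E\Hel(r,r')^2\le I_\ell.
\]
The noise $Z_{i,k}$ is independent of $(W,\F_\infty,Y_{e,i})$. So before smoothing the conditional densities are noisy, and Lemma \ref{lem:fisher} applies to them.

The vector $\bar U:=U-U^{\ell+L}$ is $\A_{\ell+L}$-measurable. The densities $r'$ and $\tau_{\bar U}g'$ are the conditional expectations of $\tau_{W+U}z_s$ and $\tau_{W+\bar U}z_s$. Put $v:=\E|U^{\ell+L}|_s^2$. By convexity and Lemma \ref{lem:fisher} (iii), both $\E\Hel(r',\tau_{\bar U}g')^2$ and $\E\Hel(\tau_{\bar U}g,\tau_Ug)^2$ are at most $vw_s$. The triangle inequality along $\tau_Ug,\tau_{\bar U}g,\tau_{\bar U}g',r',r$ now gives
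\[
\E\Hel(\tau_Ug,r)^2\le4I_\ell+8vw_s.
\]
Let $U'$ be a conditionally independent copy of $U$ given $\A_\ell$. Then $\E\Hel(g,\tau_{U-U'}g)^2\le16I_\ell+32vw_s$. Moreover $\E|U-U'|_s^4\le16\E|U^\ell|_s^4\le CR^4\be^{-4R}$ by \eqref{eq:norms}. Hence Lemma \ref{lem:fisher} (iii) yields
\[
\E J(g;U-U')\le C\big(I_\ell+vw_s+R^4\be^{-4R}w_{s+2}\big).
\]
On the other hand, $\Cov G_\ell\ge C^{-1}R^{-2}\be^{-2R}\Cov G_s$ by \eqref{eq:norms}. We have $J_s(g)\le w_s$ always, and $\E J_s(g)\ge J_s(f_s)$ by convexity. So Lemma \ref{lem:cov} gives
\[
\E J(g;U-U')\ge C^{-1}\kappa R^{-2}\be^{-2R}\big(J_s(f_s)-\ep_\ell w_s\big).
\]
Choose $R$ with $C^2\kappa^{-1}R^6\be^{-2R}\le\ep$, and then $L$ with $C^2\kappa^{-1}R^2\be^{2R}v\le\ep$. Comparing the last two displays proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entropy}]
Pass to a subsequence along which $\eta$, all $D_n$ and the corresponding averages $S_n$ of $S(i,i+n)$ exist. Put $B_n:=D_n+S_n\le2nD(Z_1)$. By Lemma \ref{lem:super}, $S_n\le n\eta+\de^{-2}$. So it suffices to prove that $D_n-S_n=o(n)$.

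Fix $\ep>0$, and choose $\varrho$ so that the upper limit of the averages of $\pi_i(\varrho)$ is at most $\ep$. Take $k=i+n$ and $e=i-m$, where $m\ge L$. With $f$ as in Lemma \ref{lem:scale}, data processing gives
\[
D(X_{i,k})-S(i,k)=D(f_0)\le D(f_{-L-R})+d(L+R)\log\be.
\]
By Lemma \ref{lem:fisher} (ii),
\[
D(f_{-L-R})\le D(z_{-m-R-1})+C\sum_{s=-m-R}^{-L-R}J_s(f_s).
\]
We bound this sum by Lemma \ref{lem:scale} with $e\le\ell\le i-L$. By the chain rule, $\sum_\ell I_\ell$ is at most $L$ times the left-hand side of the display in Lemma \ref{lem:super}. Average over $i$, let $T\to\infty$ and use $\sum w_s\le Cn$. We obtain
\begin{equation}\label{eq:main}
D_n-S_n\le C\ep n+D(z_{-m-R-1})+C'\big(B_{m+n}-B_m-B_n+\de^{-2}+1\big),
\end{equation}
where $C=C(\be,\de)$, and $C'$ does not depend on $m$ or $n$.

By Lemma \ref{lem:super} the sequence $B_n-\de^{-2}$ is superadditive. So $B_n/n$ has a finite limit $B$, and $\liminf_m(B_{m+n}-B_m)\le nB$. Letting $m\to\infty$ in \eqref{eq:main} gives $D_n-S_n\le C\ep n+o(n)$. Since $\ep$ is arbitrary, the proposition follows.
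\end{proof}

\section{An upper bound on the dimension of $\La(\ga)$}\label{sec:upper}

We first bound the pressure of the frozen system uniformly in the phases, and then transfer the bound to the parameter space.

\subsection{The pressure of the frozen system}
For $p\ge1$, $r\ge0$ and $F:\T^{p+r}\to[0,\infty)$ put
\[
\|F\|_*:=\sup_{y\in\T^r}\int_{\T^p}F(x,y)\,dx,\qquad F^{(k)}(y):=\prod_{i=0}^{k-1}F(y_{ip+1},\dots,y_{ip+p+r}).
\]

\begin{proposition}[Key proposition]\label{prop:key}
Let $d\in\{0,1,2\}$, let $F$ be upper semicontinuous, and let $\Omega\subset V_d$ be compact. Then
\[
\limsup_{k\to\infty}\ \sup_{\theta\in\R^\Z}\Big(\int_\Omega F^{(k)}(\theta+u)\,du\Big)^{1/k}\le\max\big\{\|F\|_*,\ \be^{-dp}\max F\big\}.
\]
\end{proposition}
\begin{proof}
The case $d=0$ is trivial, and we argue by induction on $d$. The function $F$ is a decreasing limit of positive Lipschitz functions, and by compactness the right-hand side converges along this sequence. So we may assume that $F$ is positive and Lipschitz, and that the right-hand side equals $1$. A translation of $u$ can be absorbed in $\theta$, so we may take $\Omega$ to be the unit ball of $|\cdot|_0$. Write the left-hand side as $e^{p\omega}$, and suppose that $\omega>0$.

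For $ip<j\le(i+1)p$ let $\psi_j(u):=p^{-1}\log F((\theta+u)_{ip+1},\dots,(\theta+u)_{ip+p+r})$, and let $\Psi_{i,k}:=\sum_{i<j\le k}\psi_j$. Along a sequence $T\to\infty$ choose $\theta=\theta(T)$ with $\int_\Omega e^{\Psi_{0,T}}\ge e^{\omega T-o(T)}$. Let $W$ have density proportional to $e^{\Psi_{0,T}}$ on $\Omega$. Then $h_0$ is bounded, and $h_T$ is at least the differential entropy of $W$. Hence
\begin{equation}\label{eq:gibbs}
\E\Psi_{0,T}(W)-(h_0-h_T)\ge\omega T-o(T).
\end{equation}

We claim that this sequence is diffuse. Let $k=i+L$ with $L\ge2$. As $L\to\infty$ we have, uniformly in $\theta$, $i$, $x\in V_d$ and $t\in\R$,
\begin{align}
\E\exp\Psi_{i,k}(x-G_{i,k})&\le e^{\omega L+o(L)},\label{eq:all}\\
\E\big[\exp\Psi_{i,k}(x-G_{i,k});\ |\be^ib(G_{i,k})-t|\le2L\be^{-L}\big]&\le e^{o(L)}.\label{eq:strip}
\end{align}
Indeed, by \eqref{eq:cov} the density of $G_{i,k}$ is at most a constant times that of $G_i$. Shift the indices, discard the incomplete blocks, and cover $V_d$ by translates of $\Omega$. Then \eqref{eq:all} follows from the definition of $\omega$. For \eqref{eq:strip}, integrate first over cosets of $V_{d-1}$. By induction each gives at most $\be^Le^{o(L)}$, and the strip has width $O(L\be^{-L})$.

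Let $\phi_i$ be the density of $W^i$, and put
\[
\Xi_i:=\Psi_{i,k}(W^k)+\log\phi_i(W^i)-\log\phi_k(W^k).
\]
Since $W^i-W^k$ is independent of $W^k$, every non-negative measurable $g$ satisfies
\[
\E\big[e^{\Xi_i}g(W^i,W^i-W^k)\big]=\int\phi_i(x)\,\E\big[e^{\Psi_{i,k}(x-G_{i,k})}g(x,G_{i,k})\big]\,dx.
\]
In particular $\E e^{\Xi_i}\le e^{\omega L+o(L)}$. By \eqref{eq:norms} and the Lipschitz property, $\E|\Psi_{i,k}(W^k)-\Psi_{i,k}(W)|\le C$. So by \eqref{eq:gibbs} the average of $\E\Xi_i$ over $i<T$ has lower limit at least $\omega L-C$. The exponential moment gives $\E(\Xi_i-\omega L)_+=o(L)$, and therefore the average of $\E(\omega L-\Xi_i)_+$ is $o(L)$ too. Thus the average of $\PP(\Xi_i<\omega L/2)$ tends to $0$ as $T\to\infty$ and then $L\to\infty$.

On the other hand, by \eqref{eq:strip}, for every measurable $g$
\[
\PP\big(\Xi_i\ge\omega L/2,\ |\be^ib(W^i-W^k)-g(W^i)|\le2L\be^{-L}\big)\le e^{-\omega L/2+o(L)}.
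\]
Also $U^i=(W^i-W^k)+U^k$, and $|\be^ib(U^k)|>L\be^{-L}$ has probability $O(L^{-2})$. Hence the averages of $\pi_i(\be^{-L})$ tend to $0$, which proves the claim.

Since $\|F\|_*\le1$, a product of consecutive factors of $F^{(k)}$ has integral at most $1$ over the torus. Apply $\E g(X)\le D(X)+\log\int e^g$ to the logarithm of the product of those factors whose indices all lie in $(i,i+n]$. This gives
\[
D(X_{i,i+n})\ge\E\Psi_{i,i+n}(W)-C\de n-C,
\]
where $C$ does not depend on $\de$. By \eqref{eq:gibbs}, the limits in Proposition \ref{prop:entropy} then satisfy $D_n\ge n(\eta+\omega-C\de)-C$. For $\de<\omega/C$ this contradicts that proposition.
\end{proof}

\subsection{Passing to the parameter space}

\begin{proposition}\label{prop:upper}
For all $q,\ga>0$ and every interval $O\subset(0,1)$,
\[
\dim_H(\La(\ga)\cap O)\le q\ga+\sup_{\la\in O}\max\Big\{2-\frac{M(q)}{\chi(\la)},\,0\Big\}.
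\]
\end{proposition}
\begin{proof}
Let $\be$ be transcendental with $1/\be\in O$, and let $0<\ep<\chi:=\log\be$. Put $\omega:=\max\{2\chi-M(q),0\}$. Let $F(y):=|\cos\pi y|^q+c$, where $c>0$ is so small that $\max\{\be^2\int F,\max F\}<e^{\omega+\ep}$.

Consider the progressions $x_j=\xi\zeta^j$ with $1\le\xi\le\be+1$ and $\zeta$ in a small neighbourhood $O'$ of $\be$. An \emph{$n$-class} is a non-empty set of these on which $(\lfloor x_{n-1}\rfloor,\lfloor x_n\rfloor)$ takes a given value. Let $\Sigma_n$ be the sum, over all $n$-classes, of the supremum of $\prod_{j=1}^nF(x_j)$ on the class. We claim that, if $O'$ is small enough,
\begin{equation}\label{eq:Sigma}
\Sigma_n\le Ce^{(\omega+2\ep)n}.
\end{equation}

Let $P$ be large, let $O'$ be small and $n$ large in terms of $P$, and fix an $n$-class with a member $x$. Put $\theta_j:=x_{n+j}$. Choose any point $x'$ in each intersection of this class with an $(n+P)$-class, and let $u\in V_2$ correspond to $x'$ as in \eqref{eq:freeze}. The sets
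\[
\{u+v:\ v\in V_2,\ |v_{P-1}|\le1,\ |v_P|\le1\}
\]
have volume comparable to $\be^{-2P}$, have bounded overlap, and lie in a fixed compact set. By \eqref{eq:norms} and uniform continuity, $\log F^{(P)}(\theta+\cdot)$ varies by $o(P)$ on each of them. So Proposition \ref{prop:key} with $d=2$ gives
\[
\sum_{x'}\prod_{j=1}^PF(x'_{n+j})\le e^{(\omega+2\ep)P}.
\]
Thus $\Sigma_{n+P}\le e^{(\omega+2\ep)P}\Sigma_n$ for all large $n$, which proves \eqref{eq:Sigma}.

We may assume that $|\log\zeta-\chi|<\ep$ on $O'$. On an $n$-class the ratio $\zeta=x_n/x_{n-1}$ then varies by at most $Ce^{-(\chi-\ep)n}$. Suppose that $\zeta\in O'$ and $1/\zeta\in\La(\ga)$. For infinitely many $n$ there is $\xi\in[1,\zeta)$ with
\[
\prod_{j=1}^nF(\xi\zeta^j)\ge|\widehat\mu_{1/\zeta}(\xi\zeta^n)|^q\ge e^{-q(\ga+\ep)(\chi+\ep)n}.
\]
By \eqref{eq:Sigma} the number of $n$-classes containing such a progression is at most $Ce^{sn}$, where $s:=\omega+2\ep+q(\ga+\ep)(\chi+\ep)$. So the set of these $\zeta$ has dimension at most $s/(\chi-\ep)$. Countably many such neighbourhoods cover the transcendental points of $O$, and the remaining points are countable. Since $\ep$ can be taken arbitrarily small at each point, the proposition follows.
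\end{proof}

\section{Proof of Theorem \ref{th:1}}\label{sec:th1}

It remains to find frequencies at which the product of cosines is large. We treat $d=1$ and $d=2$ together, since the second case is needed for Theorem \ref{th:2}. Fix $q>0$ with $H(q)<d\log\be$, and put
\[
\sigma:=M'(q),\qquad\omega:=d\log\be-H(q)>0.
\]

Let $K\ge3$ be an integer, large in terms of $\be$. Given $\theta\in\R^\Z$, an \emph{$n$-cell} is a set
\[
\big\{u\in V_d:\ m_j\le K(\theta_j+u_j)\le m_j+1\ \text{ for }n-d<j\le n\big\},
\]
and $m\in\Z^d$ is its \emph{label}. Its volume is a constant times $\be^{-dn}$. An $(n+p)$-cell is \emph{$t$-good} in an $n$-cell $\Omega$ if it lies in the interior of $\Omega$ and
\[
\sum_{n<j\le n+p}\varphi(\theta_j+u_j)>-tp\qquad\text{at all its points}.
\]
After shifting the indices and adding an element of $V_d$ to $\theta$, we may assume that $n=0$, that $K\theta_j\in\Z$ for $-d<j\le0$, and that $\Omega$ is
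\[
\Omega_0:=\{u\in V_d:\ 0\le u_j\le1/K\ \text{ for }-d<j\le0\}.
\]
The good cells then depend only on $\Theta:=(\theta_1,\dots,\theta_p)$ modulo $1$, which we call the \emph{phase} of $\Omega$. We represent it in $[0,1]^p$. For a fixed label, being $t$-good is an open condition on $\Theta$.

\begin{proposition}\label{prop:good}
For every $\ep>0$ there is $P$ such that, for every phase, at least $e^{(\omega-\ep)P}$ of the $P$-cells are $(\sigma+\ep)$-good in $\Omega_0$.
\end{proposition}

We first prove a crude statement for all phases, and then a sharp one for most phases.

\begin{lemma}\label{lem:crude}
For all large $p$ and every phase, the $6$-good $p$-cells fill at least half of $\Omega_0$.
\end{lemma}
\begin{proof}
Let $u$ be uniform in $\Omega_0$. For $j\ge1$ the variable $u_j$ has a unimodal density bounded by $2K\be^{-j}$. So $y_j:=\theta_j+u_j$ has density at most $1+2K\be^{-j}$ modulo $1$. By \eqref{eq:norms}, for $j\le p$ the variable $y_j$ varies on a $p$-cell by at most $\eta_j:=C(p-j+1)\be^{j-p}/K$, where $C=C(\be)$.

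We discard three events. The first is that $\|y_j-\frac12\|\le2\eta_j$ for some $1\le j\le p$. Its probability is $O(1/K+p^2\be^{-p})$, which is less than $1/6$. The second is that $\sum_{j=1}^p\varphi(y_j)<-5p$. Since $\int\varphi=-\log2$, its probability is less than $1/6$ by Markov's inequality. The third is that the $p$-cell of $u$ meets $\partial\Omega_0$, which has probability $o(1)$. For any remaining $u$, each $\varphi(y_j)$ drops by at most $\log2$ on the cell of $u$. So this cell is $6$-good.
\end{proof}

\begin{lemma}\label{lem:most}
Let $\ep>0$. Along a sequence $p\to\infty$, the phases for which at least $e^{(\omega-\ep)p}$ of the $p$-cells are $(\sigma+\ep)$-good have measure tending to $1$.
\end{lemma}
\begin{proof}
It suffices to prove this for small $\ep$, with $\ep$ replaced by $8\ep$ in the conclusion. For large $p_0$, truncating $\rho_q^{\otimes p_0}$ at height $e^{(H(q)+\ep/2)p_0}$ removes little mass, by the law of large numbers. Normalize the truncation and mix in a small amount of Haar measure. As $\varphi\le0$, we obtain a continuous positive density $g$ on $\T^{p_0}$ with
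\[
g\le e^{(H(q)+\ep)p_0}\le\be^{dp_0},\qquad\int g(y)\sum_j\varphi(y_j)\,dy>-(\sigma+\ep)p_0.
\]
Put $n:=kp_0$ and $p:=n+\lceil\ep n\rceil$, and let $\Theta$ be uniformly distributed. Let $\Omega_1$ be a closed ball in the interior of $\Omega_0$, and let $A_k$ be the mean of $g^{(k)}(\Theta+u)$ over $u\in\Omega_1$.

We have $\E A_k=1$, and $A_k\le e^{o(k)}$ by Proposition \ref{prop:key}. So $\PP(A_k\ge1/2)\ge e^{-o(k)}$. We amplify this by concentration, as in Frieze \cite{Fr}. Changing one of the $k$ independent blocks of $\Theta$ changes $\log A_k$ by at most $\log(\max g/\min g)$. By the bounded differences inequality \cite{Mc}, $\PP(|\log A_k-\E\log A_k|>tk)\le2e^{-ct^2k}$ for all $t>0$. It follows that $A_k\ge e^{-o(k)}$ with probability tending to $1$.

Let $\Omega_2$ be the union of the $p$-cells that are $6$-good in some $n$-cell meeting $\Omega_1$. It lies in the interior of $\Omega_0$ for large $k$. On an $n$-cell $\log g^{(k)}$ varies by $o(k)$. So Lemma \ref{lem:crude} gives, with probability tending to $1$,
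\begin{equation}\label{eq:mass}
\int_{\Omega_2}g^{(k)}(\Theta+u)\,du\ge e^{-o(k)}.
\end{equation}

Let $\mathcal T$ be the set of $y\in\T^n$ with $\sum_j\varphi(y_j)>-(\sigma+\ep)n$ and $\|y_j-\frac12\|\ge\be^{-\ep n/2}$ for all $j$. Since $g$ is bounded and $e^{-\varphi/2}$ is integrable, the Chernoff bound and a union bound show that the complement of $\mathcal T$ has $g^{(k)}$-mass at most $e^{-ck}$ for large $k$. By Fubini's theorem and Markov's inequality, with probability tending to $1$ the points $u$ with $\Theta+u\notin\mathcal T$ contribute at most $e^{-ck/2}$ to \eqref{eq:mass}. The other points of $\Omega_2$ then have volume at least $e^{-(H(q)+\ep)n-o(n)}$, so they meet at least $e^{(\omega-2\ep)p}$ of its $p$-cells.

On such a cell each of the first $n$ coordinates varies by $O(p\be^{-\ep n})=o(\be^{-\ep n/2})$. So the sum of $\varphi$ over all $p$ coordinates exceeds $-(\sigma+\ep)n-o(n)-6(p-n)$, and the cell is $(\sigma+8\ep)$-good.
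\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
Let $\ep$ be small, and choose an integer $N_0$ with $N_0^\ep>4K^d$. Take a large $p$ from Lemma \ref{lem:most} and put $N:=\lceil e^{(\omega-\ep)p}\rceil$. By the two lemmas, openness and compactness, we can divide $[0,1]^p$ into small closed cubes of two kinds:
\begin{itemize}
\item a \emph{regular} cube carries $N$ labels that are $(\sigma+\ep)$-good for all its phases;
\item a \emph{singular} cube carries $N_0$ labels that are $6$-good for all its phases.
\end{itemize}
The singular cubes can be taken to have total volume at most $1/N_0$.

Fix $\theta$ and build a tree of cells with root $\Omega_0$. The children of a cell are given by the labels of a cube containing its phase, and the cell is called regular or singular accordingly. We show that most branches have few singular cells.

For a cube $Q$ and one of its labels $m$, let $E(Q,m)\subset\T^{d+p}$ consist of all $(\theta'_j+u_j)_{-d<j\le p}$ such that $K\theta'_j\in\Z$ for $j\le0$, $(\theta'_1,\dots,\theta'_p)\in Q$, and $u$ lies in the corresponding $p$-cell with label $m$. This set is compact. Fix its last $d$ coordinates. Then $u$ is an affine function of $\theta'_{p-d+1},\dots,\theta'_p$. For each of the $K^d$ choices of $(\theta'_j)_{-d<j\le0}$ modulo $1$, the first $p$ coordinates are an affine function on $Q$ with Jacobian $\pm\be^{-dp}$. Hence
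\[
\|1_{E(Q,m)}\|_*\le K^d\be^{-dp}|Q|.
\]
Let $E_1$ and $E_2$ be the unions of these sets over the regular and the singular cubes, and put
\[
F:=\frac{\be^{dp}}{2K^d}\big(N^{-1}1_{E_1}+1_{E_2}\big).
\]
Then $F$ is upper semicontinuous, $\|F\|_*\le1$ and $F\le\be^{dp}$.

For a cell $\Omega$ of generation $k$ let $s(\Omega)$ be the number of singular cells among its $k$ proper ancestors. With the indices shifted by $d$, we have $F^{(k)}(\theta+u)\ge\be^{dpk}(2K^d)^{-k}N^{s(\Omega)-k}$ on $\Omega$. So Proposition \ref{prop:key} gives, uniformly in $\theta$,
\[
\sum_\Omega N^{s(\Omega)-k}\le(2K^d)^ke^{o(k)}.
\]
A branch chosen by picking children uniformly reaches $\Omega$ with probability $N^{s(\Omega)-k}N_0^{-s(\Omega)}$. Hence it has $s(\Omega)>\ep k$ with probability at most $2^{-k}e^{o(k)}<1/2$. Each cell with $s(\Omega)\le\ep k$ has probability at most $N^{-(1-\ep)k}$, so there are at least $N^{(1-\ep)k}/2$ of them. They are $(\sigma+7\ep)$-good $kp$-cells. Taking $P=kp$ with $k$ large and renaming $\ep$ completes the proof.
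\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
For (i) take $\be=1/\la$, $d=1$, $\theta=0$ and $q<q_\la$. Iterating Proposition \ref{prop:good} gives a nested sequence of good cells. Their common point is $(\xi\be^j)$ for some $0<\xi<1/K$. Then $\widehat\mu_\la(\xi)\ne0$ and
\[
|\widehat\mu_\la(\xi\be^{kP})|\ge|\widehat\mu_\la(\xi)|\,e^{-(\sigma+\ep)kP}\qquad(k\ge1).
\]
So $\ga(\la)\le(M'(q)+\ep)/\chi$. Letting $\ep\to0$ and $q\nearrow q_\la$ proves (i).

Now put $\ga_\flat(\la):=\sup_{0<q\le\bar q}(M(q)-\chi)/(q\chi)$, and suppose that $\ga(\la)<\ga_\flat(\la)$. Choose a rational $\ga$ between these numbers, and $q\le\bar q$ with $2+q\ga-M(q)/\chi<1$. By Proposition \ref{prop:upper}, $\la$ lies in an interval $O$ with rational endpoints such that $\dim_H(\La(\ga)\cap O)<1$. There are only countably many such sets, so $\ga(\la)\ge\ga_\flat(\la)$ almost everywhere.

If $q_\la\le\bar q$, then $\ga_\flat=\ga_*$. Together with (i) and Lemma \ref{lem:M} this proves (ii). If $q_\la>\bar q$, the concavity of $M$ gives
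\[
\ga_\flat(\la)\ge\frac{M(\bar q)}{2\bar q\chi}\ge\frac{M(q_\la)}{2q_\la\chi}>\frac{\ga_*(\la)}2,
\]
and (iii) follows.
\end{proof}

\section{Proof of Theorem \ref{th:2}}\label{sec:th2}

The upper bounds in Theorem \ref{th:2} follow from Proposition \ref{prop:upper}, applied with $q$ in case (i) and with $\bar q$ in case (ii). The lower bounds will follow from the next statement.

\begin{proposition}\label{prop:lower}
Suppose that $\log\be<H(q)<2\log\be$ and $M'(q)<\ga\log\be$. Then
\[
\Delta(1/\be,\ga)\ge2-\frac{H(q)}{\log\be}.
\]
\end{proposition}

We keep the notation of Section \ref{sec:th1}, with $d=2$. The first step is to choose good cells that belong to different ratios.

\begin{lemma}\label{lem:sep}
In Proposition \ref{prop:good} one can require in addition that $|b(u)-b(u')|>\be^{-P}$ whenever $u$ and $u'$ lie in different chosen cells.
\end{lemma}
\begin{proof}
Let $\ep$ be so small that $H(q)-q\ep>\log\be$, and take $P$ from Proposition \ref{prop:good}. By Markov's inequality the compact set $\{y\in\T^P:\sum_j\varphi(y_j)\ge-(\sigma+\ep)P\}$ has measure at most $e^{-(H(q)-q\ep)P}<\be^{-P}$. So it has a closed neighbourhood $E$ of measure at most $\be^{-P}$.

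Iterating Proposition \ref{prop:good} $k$ times gives at least $e^{(\omega-\ep)n}$ good $n$-cells, where $n=kP$. Since $u_n-\be u_{n-1}=\be^nb(u)$, the functional $b$ varies by $O(\be^{-n})$ on each of them. We count those that contain a point $u$ with $|b(u)-b_0|\le C\be^{-n}$, for a given $b_0$.

For such a point, consider all $u'\in V_2$ with $b(u')=b_0$ and $|u'_n-u_n|\le1$. They satisfy $|u'_j-u_j|\le C(n-j+1)\be^{j-n}$ for $j\le n$. So all but the last $O(1)$ blocks of $\theta+u'$ lie in $E$. These $u'$ form a segment of length comparable to $\be^{-n}$ in a bounded part of a fixed coset of $V_1$. By Proposition \ref{prop:key} with $d=1$ and $F=1_E$, the union of the segments has length at most $\be^{-n}e^{o(n)}$. Thus $u_n$ lies in one of $e^{o(n)}$ unit intervals, and it determines $u_{n-1}$ up to $O(1)$. So the count is $e^{o(n)}$, uniformly in $\theta$ and $b_0$.

A greedy selection now leaves $e^{(\omega-2\ep)n}$ cells with the required separation, for large $k$. Replace $P$ by $n$ and rename $\ep$.
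\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Choose a small $\ep$ with $\sigma+\ep<\ga(\log\be-\ep)$. Take $P$ from Lemma \ref{lem:sep} and put $N:=\lceil e^{(\omega-\ep)P}\rceil$. An \emph{$n$-window} is the set of positive progressions $x_j=\xi\zeta^j$ for which $(Kx_{n-1},Kx_n)$ lies in a given closed unit square with integer vertices.

We first choose a starting window on which no cosine vanishes. Let $\xi$ be uniform in $[1/8,1/4]$, and consider an $n$-window containing $(\xi\be^j)$. On it $\zeta=\be+O(\be^{-n})$, and $x_j$ varies by at most $C(n-j+1)\be^{j-n}/K$ for $0\le j\le n$. As in Lemma \ref{lem:crude}, the probability that $\|\xi\be^j-\frac12\|$ is at most this amount for some $1\le j\le n$ is $O(1/K)+o(1)<1$. For $j\le0$ we have $0<x_j<1/2$ on the window. So for every large $n_0$ there is an $n_0$-window on which
\[
\zeta=\be+O(\be^{-n_0})\qquad\text{and}\qquad\widehat\mu_{1/\zeta}(x_{n_0})\ne0.
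\]

Now take any $n$-window inside it, with $n\ge n_0$. Let $x$ be the progression at its lower corner, put $\theta_j:=x_{n+j}$, and identify the window with $\Omega_0$ as in \eqref{eq:freeze}. The conclusions of Lemma \ref{lem:sep} are open conditions and the set of phases is compact, so the cells can be chosen to satisfy them with a margin independent of the phase. By \eqref{eq:freeze}, if $n_0$ is large, the $(n+P)$-windows with the chosen labels are as close as we wish to the chosen cells. Hence our $n$-window contains $N$ windows of level $n+P$ on which
\begin{equation}\label{eq:block}
\sum_{n<j\le n+P}\varphi(x_j)>-(\sigma+\ep)P.
\end{equation}
Let $x',x''$ lie in two different ones, with ratios $\zeta',\zeta''$, and let $u\in V_2$ be the difference of the corresponding points of $\Omega_0$. Since $b(u)=u_0-\be u_{-1}$, for large $n_0$ we have
\begin{equation}\label{eq:gap}
|\zeta'-\zeta''|=\frac{|u_0-\zeta''u_{-1}|}{x'_{n-1}}\ge\frac{\be^{-P}}{2x'_{n-1}}\ge c\,e^{-(\log\be+\ep)n}.
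\end{equation}

Iterating gives an $N$-ary tree of windows. Each branch determines a progression, and by \eqref{eq:block} its ratio $\zeta$ satisfies $\ga(1/\zeta)\le(\sigma+\ep)/\log\zeta<\ga$. Push the uniform measure on branches forward to these ratios. By \eqref{eq:gap}, an interval shorter than $ce^{-(\log\be+\ep)(n_0+kP)}$ has measure at most $N^{-k}$. By the mass distribution principle the set of ratios has dimension at least $(\omega-\ep)/(\log\be+\ep)$. It lies within $O(\be^{-n_0})$ of $\be$. Letting $n_0\to\infty$ and then $\ep\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
Since $M'(q)=\ga\chi$, the claimed lower bound equals $2-H(q)/\chi$. We may assume that it is positive. From $\ga<\ga_*(\la)$ we get $q>q_\la$, so $\chi<H(q)<2\chi$. Take $q'>q$ close to $q$. Then Proposition \ref{prop:lower} applies to $q'$ and every transcendental $\be$ close enough to $1/\la$. Letting $\be\to1/\la$ gives $\Delta(\la,\ga)\ge2-H(q')/\chi$, and it remains to let $q'\searrow q$.
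\end{proof}

\end{document}
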